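\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\def\RR{{\mathbb R}} \def\ZZ{{\mathbb Z}}
\def\cB{{\cal B}} \def\cF{{\cal F}} \def\cG{{\cal G}}
\def\cS{{\cal S}} \def\cU{{\cal U}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Id}{Id}

\newtheorem{mainthm}{Theorem}
\newtheorem{ques}{Question}
\newtheorem*{thmempty}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}

\title{Diffeomorphisms with trivial centralizer in the $C^r$ topology, $r<\infty$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every finite $r\geq 2$, any $C^r$ diffeomorphism of a closed connected manifold can be $C^r$ approximated by one that commutes with no $C^r$ diffeomorphism other than its powers. This settles Smale's twelfth problem in finite regularity. The same holds among volume-preserving and among symplectic diffeomorphisms. The property is $C^r$ generic for symplectomorphisms, and in the two other settings when the Euler characteristic is not zero. On every manifold, the centralizer of a generic diffeomorphism is the closure of the group of its powers.
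\end{abstract}

\section*{Introduction}

Throughout, $M$ is a smooth connected compact manifold without boundary. The symmetries of $f\in\Diff^r(M)$ form its {\em centralizer}
$$Z^r(f):=\{g\in\Diff^r(M): fg=gf\},$$
which is called {\em trivial} when it reduces to the cyclic group $\langle f\rangle$. The first part of the following question is the twelfth problem on S.~Smale's list.

\begin{ques}[\cite{Sm2,Sm3}]\label{q.smale}
Do the diffeomorphisms with trivial centralizer form
\begin{enumerate}
\item a dense subset of $\Diff^r(M)$?
\item a residual subset?
\item a subset with dense interior?
\end{enumerate}
\end{ques}

The earlier answers are of three kinds.
\begin{itemize}
\item On the circle and for $r\geq 2$, N.~Kopell \cite{Ko} answered all three parts positively.
\item For $r=1$, after the work of Y.~Togawa \cite{To} on Axiom A systems, C.~Bonatti, S.~Crovisier and A.~Wilkinson proved that the centralizer is generically trivial, first for conservative diffeomorphisms \cite{BCW1} and then in $\Diff^1(M)$ \cite{BCW2}. With G.~Vago they showed that the third part fails \cite{BCVW}.
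\item For $r\geq 2$ and $\dim M\geq 2$, generic triviality has been obtained, mostly in class $C^\infty$, under assumptions of hyperbolicity \cite{PY,F} or partial hyperbolicity \cite{Bu1}. There are also partial results on hyperbolic basic sets \cite{RV} and for area-preserving maps of the sphere \cite{Bu2}.
\end{itemize}
See \cite{DWWX} for recent work on centralizers. To our knowledge, even the first part of Question~\ref{q.smale} was open for $r\geq 2$ on every manifold of dimension at least two.

We treat all finite values of $r$. When $M$ is given a smooth volume form $\mu$ or a smooth symplectic form $\omega$, we write $\Diff^r_\mu(M)$ and $\Symp^r(M)$ for the groups of $C^r$ diffeomorphisms that preserve it, with the $C^r$ topology. Centralizers are always taken in the whole group $\Diff^r(M)$.

\begin{mainthm}\label{t.main}
Let $\dim M\geq 2$ and let $r\geq 2$ be an integer.
\begin{enumerate}
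\item[(a)] The diffeomorphisms $f$ such that $Z^r(f)=\langle f\rangle$ are dense in each of the spaces $\Diff^r(M)$, $\Diff^r_\mu(M)$ and $\Symp^r(M)$.
\item[(b)] They form a residual subset of $\Symp^r(M)$.
\item[(c)] If $\chi(M)\neq 0$, they form a residual subset of $\Diff^r(M)$ and of $\Diff^r_\mu(M)$. For arbitrary $M$, each of these two spaces contains a residual set in which every diffeomorphism with at least one periodic point has trivial centralizer.
\end{enumerate}
\end{mainthm}

Together with \cite{Ko,BCW2}, this answers the first part of Question~\ref{q.smale} for every $M$ and every finite $r\geq 1$. It also extends the symplectic theorem of \cite{BCW1} from $r=1$ to every finite $r$.

From now on $d=\dim M\geq 2$, the integer $r\geq 2$ is fixed, and $\cG$ is any one of the three groups above. The proof of (b) and (c) has two steps. The first describes the generic centralizer on every manifold.

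\begin{mainthm}\label{t.closure}
For $f$ in a residual subset of $\cG$, the centralizer $Z^r(f)$ is the closure of $\langle f\rangle$ in the $C^r$ topology, and $Z^r(f)/\langle f\rangle$ has no torsion.
\end{mainthm}

In particular a generic $f$ has an abelian centralizer, has no proper root and no nontrivial symmetry of finite order, and does not embed in a $C^r$ flow. The statement is reminiscent of J.~King's weak closure theorem \cite{Ki} in ergodic theory. On the circle, the centralizer and the closure of the powers were compared by J.-C.~Yoccoz \cite{Y}.

Call $f$ {\em rigid} if $f^{n_i}\to\Id$ in the $C^r$ topology for some sequence $n_i\to+\infty$. If $f$ is not rigid, then $\langle f\rangle$ is discrete, hence closed. The second step is the following.

\begin{mainthm}\label{t.rigid}
Suppose that the rigid diffeomorphisms are dense in a non-empty open set $\cU\subset\cG$. Then no element of $\cU$ has a periodic point. Moreover $\chi(M)=0$, and $\cG$ is not the group $\Symp^r(M)$.
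\end{mainthm}

Theorem~\ref{t.main} (b) and (c) follow by taking for $\cU$ the interior of the closure of the set of rigid diffeomorphisms. Indeed, the rigid diffeomorphisms outside $\cU$ form a nowhere dense set, so by Theorem~\ref{t.closure} a generic $f$ either has trivial centralizer or belongs to $\cU$.

We do not obtain residuality in $\Diff^r(M)$ when $\chi(M)=0$, nor in $\Diff^r_\mu(M)$ when $\chi(M)=0$ and $d\geq 3$. Theorem~\ref{t.closure} says exactly what is missing. Rigidity is a $G_\delta$ condition, and a rigid diffeomorphism of infinite order has uncountable centralizer, since the closure of its powers has no isolated point. The second part of Question~\ref{q.smale} is therefore {\em equivalent} to:

\begin{ques}
Are the rigid diffeomorphisms nowhere dense in $\cG$?
\end{ques}

By Theorem~\ref{t.rigid}, a positive answer would follow from a weak form of the $C^r$ closing conjecture: the density of the diffeomorphisms that have a periodic point. We prove nothing for $r=\infty$, and the diffeomorphisms we construct are only known to be $C^r$. We do not address the third part of Question~\ref{q.smale}.

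Several ideas come from earlier work. Accumulating small perturbations along an orbit, so as to distinguish it from all others, is the strategy of \cite{To,BCW1}. The use of compact sets of symmetries is taken from the treatment of the Lipschitz centralizer in \cite{BCW2}. The fact that a contraction constrains the top derivative of a commuting map goes back to \cite{Ko}. The new ingredient is a distortion of order $r$, measured by finite differences, which can be created in a number of iterates {\em independent of the diffeomorphism}. It is the subject of Section~\ref{s.distortion}, where Theorems~\ref{t.main}~(a) and~\ref{t.closure} are proved. Theorem~\ref{t.rigid} is proved in Section~\ref{s.rigid}.

\section{Distortion of order $r$}\label{s.distortion}

We begin with an informal description. Let $f$ be an irrational rotation of the circle. A perturbation of $C^r$ size $\eps$, supported in an interval of length $\rho$, can move a point by about $\eps\rho^r$. Doing this at $n$ consecutive iterates of $x$ shifts the orbit of $x$ by about $n\eps\rho^r$, while the orbits of $x+\rho,\dots,x+r\rho$ do not move. Suppose that $g$ commutes with the perturbed map and sends this orbit segment to a place where nothing was changed. Then the shift must appear in an $r$-th finite difference of $g$, at one end of the segment or the other. Such a difference is at most $\|g\|_{C^r}\rho^r$. So $g$ has a large norm as soon as $n\eps$ is large.

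This argument survives in any dimension as long as the derivatives of the iterates of $f$ at $x$, and their inverses, remain bounded in the future or in the past. When they do not, we will find a direction at $x$ that is strongly contracted in the future, and one that is strongly contracted in the past. A single perturbation is then enough. It is detected by a finite difference that uses both directions.

\subsection{Excluding compact sets of symmetries}

Embed $M$ in a Euclidean space $E$ and give it the induced metric. For $\varphi\colon M\to E$ put $\|\varphi\|_k=\max_{0\leq j\leq k}\sup\|\nabla^j\varphi\|$. The norm $\|\cdot\|_r$ defines the topology of $\cG$. For $L\geq 1$ let
$$B_L=\{g\in\Diff^r(M):\ \|g\|_r\leq L,\ \|g^{-1}\|_1\leq L\},$$
and let $\cB_L$ be the closure of $B_L$ for $\|\cdot\|_0$. By Ascoli's theorem $\cB_L$ is compact, and uniform convergence in $\cB_L$ implies $C^{r-1}$ convergence. Its elements are $C^{r-1}$ diffeomorphisms satisfying $\|Dg\|,\|Dg^{-1}\|\leq L$.

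For a compact set $K\subset\cB_L$, define
$$O(K)=\{f\in\cG:\ f\text{ commutes with no element of }K\}.$$
By compactness of $K$, this set is open in $\cG$, {\em even for the $C^0$ topology}.

Let $\cS$ be the set of $f\in\cG$ such that, for every $k\geq 1$ and $p\in\Fix(f^k)$, the number $1$ is not an eigenvalue of $D_pf^k$. It is residual in $\cG$, by the Kupka--Smale theorem \cite{Sm1} and its conservative versions due to C.~Robinson \cite{R}. For $f\in\cS$ each set $\Fix(f^k)$, $k\ne0$, is finite. In particular the powers of $f$ are pairwise distinct.

Here is the main perturbation result.

\begin{prop}\label{p.main}
For every $L\geq 1$ and $\eps>0$ there is an integer $N=N(L,\eps)$ with the following property. Let $f\in\cS$, and let $K\subset\cB_L$ be a compact set that contains none of the maps $f^k$, $|k|\leq N$. Then there exists $h\in\cG$, with $\|h-\Id\|_r\leq\eps$ and with $\|h-\Id\|_0$ arbitrarily small, such that $hf\in O(K)$.
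\end{prop}

The property persists if $N$ is increased. Note also that
\begin{equation}\label{e.compose}
\|hf-f\|_r=\|(h-\Id)\circ f\|_r\leq C\,\|h-\Id\|_r,
\end{equation}
where $C$ depends only on a bound for $\|f\|_r$. We first derive the two theorems from the proposition.

\begin{proof}[Proof of Theorem~\ref{t.main} (a)]
Fix $f_1\in\cS$ and $\delta>0$. We look for a diffeomorphism with trivial centralizer in the ball $\{f\in\cG:\|f-f_1\|_r\leq\delta\}$. We may take $\delta$ so small that this ball is complete. Let $C$ be such that (\ref{e.compose}) holds on the ball. Choose once and for all an increasing sequence
$$N_j\geq N(j,\,2^{-j-1}\delta/C),\qquad j\geq 1.$$

We construct diffeomorphisms $f_j\in\cS$ in the ball, $C^0$ open neighborhoods $W_j\subset\cG$ of $f_j$, and numbers $\eta_j>0$, starting from $W_1=\cG$ and $\eta_0=1$. Given $f_j$ and $W_j$, choose $\eta_j<\eta_{j-1}/2$ such that
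\begin{equation}\label{e.separate}
\|f_j^k-f_j^l\|_0>6\eta_j\quad\text{whenever } k\neq l \text{ and } |k|,|l|\leq N_{j+1}.
\end{equation}
Consider the compact set and the $C^0$ open set
\begin{align*}
K_j&=\{g\in\cB_j:\ \|g-f_j^k\|_0\geq\eta_j\text{ for all }|k|\leq N_j\},\\
V_j&=\{f\in\cG:\ \|f^k-f_j^k\|_0<\eta_j\text{ for all }|k|\leq N_{j+1}\}.
\end{align*}
By Proposition~\ref{p.main}, the set $W_j\cap V_j\cap O(K_j)$ contains a diffeomorphism at $C^r$ distance at most $2^{-j-1}\delta$ from $f_j$. Being open, it contains some $f_{j+1}\in\cS$ with $\|f_{j+1}-f_j\|_r<2^{-j}\delta$. Let $W_{j+1}$ be a $C^0$ open neighborhood of $f_{j+1}$ whose $C^0$ closure in $\cG$ lies in $W_j\cap V_j\cap O(K_j)$.

The sequence $(f_j)$ converges to an element $f$ of the ball, and $f\in V_j\cap O(K_j)$ for every $j$. Let $g\in Z^r(f)$. For all large $j$ we have $g\in\cB_j\setminus K_j$, so that $\|g-f_j^{k_j}\|_0<\eta_j$ for some $|k_j|\leq N_j$. Since $f\in V_j$, this gives
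$$\|g-f^{k_j}\|_0<2\eta_j.$$
Hence $\|f^{k_j}-f^{k_{j+1}}\|_0<4\eta_j$. Using $f\in V_j$ again, $\|f_j^{k_j}-f_j^{k_{j+1}}\|_0<6\eta_j$, and (\ref{e.separate}) forces $k_{j+1}=k_j$. So $k_j$ is eventually equal to a constant $k$, and $g=f^k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.closure}]
Let $(g_m)$ be a dense sequence in $\Diff^r(M)$. For positive integers $L,m,l$, let $K_{L,m,l}\subset\cB_L$ be the $C^0$ closure of $\{g\in B_L:\|g-g_m\|_r\leq 1/l\}$. Any $C^r$ map $g$ in $K_{L,m,l}$ still satisfies $\|g-g_m\|_r\leq 1/l$, because uniform bounds on derivatives pass to limits in the sense of distributions.

The boundary of an open set is nowhere dense. So a generic $f$ belongs to $\cS$ and to the boundary of none of the sets $O(K_{L,m,l})$. Take such an $f$, an element $g\in Z^r(f)$ and $l\geq 1$. Choose $L,m$ such that $g\in K:=K_{L,m,l}$. Then $f$ is not in $O(K)$, hence not in its closure. By Proposition~\ref{p.main}, applied with $\eps$ small, $K$ must contain a power $f^k$. This gives $\|f^k-g\|_r\leq 2/l$. Since $l$ is arbitrary and $Z^r(f)$ is closed, the first assertion follows.

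For the second, fix integers $L,m\geq 1$ and $l\in\ZZ$. Let $\cF$ be the set of $f\in\cG$ for which some $g\in\cB_L$ satisfies
\begin{equation}\label{e.root}
gf=fg,\qquad g^m=f^l,\qquad\text{and }\ \|g-f^{l/m}\|_0\geq 1/L\ \text{ if $m$ divides $l$}.
\end{equation}
This set is closed, and it is enough to show that its interior is empty. Otherwise there are $f\in\cS$ and $\eps>0$ such that $hf\in\cF$ for all $h\in\cG$ with $\|h-\Id\|_r\leq\eps$. For $\eta>0$, apply Proposition~\ref{p.main} to
$$K=\{g\in\cB_L:\|g-f^k\|_0\geq\eta\text{ for all }|k|\leq N(L,\eps)\},$$
with $\|h-\Id\|_0<\eta$. The map $g$ associated to $hf$ by (\ref{e.root}) lies outside $K$. Letting $\eta\to0$ along a subsequence, we find that (\ref{e.root}) holds for $f$ and some $g=f^k$. The second condition gives $l=km$, which contradicts the third.
\end{proof}

\subsection{Reduction to one orbit segment}

Proposition~\ref{p.main} will follow from a statement about a single point.

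\begin{prop}\label{p.orbit}
For every $L\geq 1$ and $\eps>0$ there is an integer $n\geq 1$ with the following property. Let $f\in\cG$, $x\in M$ and a compact set $K\subset\cB_L$ satisfy:
\begin{itemize}
\item[a.] the points $f^j(x)$, $|j|\leq n$, are distinct, and $|\det D_xf^j|\leq 2$ for $|j|\leq n$;
\item[b.] $g(x)\neq f^k(x)$ for all $g\in K$ and $|k|\leq 2n$.
\end{itemize}
Then there exists $h\in\cG$ such that $\|h-\Id\|_r\leq\eps$ and $hf\in O(K)$. It can be chosen arbitrarily $C^0$ close to $\Id$, and supported in any given neighborhood of $\{f^j(x):|j|\leq n\}$.
\end{prop}

The bound on the determinant holds somewhere on almost every orbit, even for a dissipative map.

\begin{lemma}\label{l.jacobian}
Let $f\in\cS$ and $n\geq 1$. Let $X$ be the set of non-periodic points $x$ such that $|\det D_xf^j|\leq 2$ for all $|j|\leq n$. Then $\bigcup_{l\in\ZZ}f^l(X)$ is dense in $M$.
\end{lemma}

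\begin{proof}
The integral of $y\mapsto|\det D_yf^j|$ is the Riemannian volume of $M$, whatever $j$ is. So the series $\sum_{j\in\ZZ}2^{-|j|/n}|\det D_yf^j|$ converges for almost every $y$. For such a $y$, let $l$ be the index of a largest term and put $x=f^l(y)$. For every $j$,
$$|\det D_xf^j|=\frac{|\det D_yf^{l+j}|}{|\det D_yf^l|}\leq 2^{(|l+j|-|l|)/n}\leq 2^{|j|/n}.$$
Since $f$ has at most countably many periodic points, the orbit of almost every point meets $X$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.main}]
Take $n$ from Proposition~\ref{p.orbit} and put $N=2n$. Given $f$ and $K$, let $X$ be as in Lemma~\ref{l.jacobian}. Let $K'$ be the compact set of elements of $K$ that commute with $f$. We may assume that $K'\neq\emptyset$. For $x\in M$ and $g\in K$, put
$$\delta_x(g)=\min_{|k|\leq N}|g(x)-f^k(x)|.$$

We claim that {\em for each $g\in K'$ there is $x\in X$ with $\delta_x(g)>0$.} Otherwise the closed $f$-invariant sets $P_k=\{g=f^k\}$, $|k|\leq N$, cover $X$, and hence cover $M$ by Lemma~\ref{l.jacobian}. They are pairwise disjoint outside the finite set $\bigcup_{k=1}^{2N}\Fix(f^k)$, whose complement is connected because $d\geq 2$. As in \cite{BCW1}, we conclude that one of the $P_k$ is all of $M$. This contradicts the assumption on $K$.

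By compactness there are $x_1,\dots,x_s\in X$ such that $\max_i\delta_{x_i}>0$ on $K'$. For $g\in K'$, the condition $\delta_x(g)>0$ depends only on the orbit of $x$. So we may take the $x_i$ on distinct orbits. Choose $\delta>0$ with $\max_i\delta_{x_i}>\delta$ on $K'$. Then $K$ is the union of the compact sets
$$K_0=\{g\in K:\max_i\delta_{x_i}(g)\leq\delta\},\qquad K_i=\{g\in K:\delta_{x_i}(g)\geq\delta\}\quad(1\leq i\leq s),$$
and $f\in O(K_0)$. Choose pairwise disjoint open neighborhoods $U_i$ of the segments $\{f^k(x_i):|k|\leq N\}$.

Starting from $f_0=f$, we construct $f_i=h_if_{i-1}\in O(K_0\cup\dots\cup K_i)$, where $h_i$ is supported in $U_i$ and $\|h_i-\Id\|_r\leq\eps$. Suppose that $f_{i-1}$ has been constructed. Since $h_1,\dots,h_{i-1}$ are the identity on $U_i$, the maps $f_{i-1}^k$ and $f^k$ have the same germ at $x_i$ for $|k|\leq N$. So Proposition~\ref{p.orbit} applies to $(f_{i-1},x_i,K_i)$ and gives $h_i$ with $h_if_{i-1}\in O(K_i)$. If $h_i$ is close enough to $\Id$ in the $C^0$ topology, then $h_if_{i-1}$ remains in the $C^0$ open set $O(K_0\cup\dots\cup K_{i-1})$.

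Finally put $h=h_s\cdots h_1$, so that $hf\in O(K)$. The supports are disjoint. Hence $\|h-\Id\|_r\leq\eps$, and $\|h-\Id\|_0$ is as small as we wish.
\end{proof}

\subsection{Finite differences: proof of Proposition~\ref{p.orbit}}

We need three lemmas. The first provides the elementary perturbation.

\begin{lemma}\label{l.push}
For every $\eps>0$ there are $\kappa,s_0>0$ with the following property. If $0<s<s_0$ and $p,q\in M$ are at distance at most $\kappa s^r$, then there is $h\in\cG$, supported in the ball $B(p,s)$, such that $h(p)=q$ and $\|h-\Id\|_r\leq\eps$.
\end{lemma}

\begin{proof}
Use a finite atlas, in which $\mu$ or $\omega$ is the standard form in the conservative cases. Up to uniform constants, we may then work in $\RR^d$ with $p=0$ and $s<1$. For each basis vector $e_i$, fix a smooth vector field $Y_i$, supported in $B(0,1)$ and equal to $e_i$ on $B(0,1/2)$. In the symplectic case we obtain it by cutting off a linear Hamiltonian. In the volume-preserving case we cut off a primitive of the $(d-1)$-form $\iota_{e_i}\mu$.

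The field $Y(z)=\sum_iq_iY_i(z/s)$ is supported in $B(0,s)$, and its flow is conservative in the conservative cases. Its $C^r$ norm is $O(|q|s^{-r})=O(\kappa)$. For $\kappa$ small, its time-one map sends $0$ to $q$ and is $\eps$-close to the identity in the $C^r$ norm.
\end{proof}

Given $x\in M$ and unit vectors $u,u'\in T_xM$, we define for $\varphi\colon M\to E$ and $\rho>0$ the mixed finite difference
$$\Delta_\rho\varphi=\sum_{p,q=0}^r(-1)^{p+q}\binom rp\binom rq\,\varphi\big(\exp_x(\rho(pu+qu'))\big).$$
The second lemma bounds it for maps that almost commute with $f$.

\begin{lemma}\label{l.difference}
Let $f\in\Diff^r(M)$. Suppose that $g_i\in\cB_L$ converges to a map $g$ that commutes with $f$, and that $\rho_i\to 0$. Then for every $b\in\ZZ$, writing $A=D_xf^b$,
$$\limsup_{i\to\infty}\ \rho_i^{-r}\,\big|\Delta_{\rho_i}(f^{-b}g_if^b)\big|\ \leq\ 2^rL^3\,\|A^{-1}\|\,\min(|Au|,|Au'|)^r.$$
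\end{lemma}

\begin{proof}
By symmetry it is enough to prove the bound with $|Au|$. Changing $g_i$ by at most $\rho_i^{r+1}$ in the norm $\|\cdot\|_0$ does not affect the left-hand side, so we may assume that $g_i\in B_L$.

Let $\pi$ be the nearest-point projection of a tubular neighborhood of $M$ onto $M$. Put $F=f^{-b}\circ\pi$, $\Phi=f^b\circ\exp_x$ and $\psi_i=F\circ g_i\circ\Phi$. These maps are $C^r$, and the chain rule gives
$$\partial_u^r\psi_i=T_i+R_i,\qquad T_i=D_{g_i\circ\Phi}F\cdot(\nabla^rg_i)_\Phi(\partial_u\Phi,\dots,\partial_u\Phi).$$
Here $R_i$ is a polynomial expression in the derivatives of $F$ and $\Phi$ of order at most $r$, and in those of $g_i$ of order at most $r-1$. Since $g_i\to g$ in the $C^{r-1}$ topology, $R_i$ converges uniformly near $0\in T_xM$ to a continuous function $R$.

Writing the sum over $p$ as an integral, we get
$$\frac{\Delta_{\rho_i}(f^{-b}g_if^b)}{(-\rho_i)^r}=\sum_{q=0}^r(-1)^q\binom rq\int_{[0,1]^r}(T_i+R_i)\big(\rho_i((t_1+\dots+t_r)u+qu')\big)\,dt.$$
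The contribution of $R_i$ tends to $R(0)\sum_q(-1)^q\binom rq=0$. The upper limit of the norm of the contribution of $T_i$ is at most
$$2^r\,\|D_{g(f^b(x))}f^{-b}\|\;L\,|Au|^r.$$
Finally, the relation $f^{-b}g=gf^{-b}$ gives $D_{g(f^b(x))}f^{-b}=D_xg\circ A^{-1}\circ(D_{f^b(x)}g)^{-1}$, whose norm is at most $L^2\|A^{-1}\|$.
\end{proof}

Denote by $m(A)=\|A^{-1}\|^{-1}$ the smallest singular value of $A$. If $u$ or $u'$ realizes it, the bound of Lemma~\ref{l.difference} is $2^rL^3m(A)^{r-1}$. Since $r\geq 2$, this is small when $A$ contracts some direction strongly. The third lemma selects the times at which we perturb.

\begin{lemma}\label{l.linear}
For all $\kappa,\Lambda>0$ there is $n\geq 1$ with the following property. Let $A_j$, $|j|\leq n$, be isomorphisms between $d$-dimensional Euclidean spaces, with $A_0=\Id$ and $|\det A_j|\leq 2$. Then there are integers $-n\leq a<b\leq n$, a set $J\subset\{a+1,\dots,b\}$ and numbers $c,\tau>0$ such that:
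\begin{enumerate}
\item $m(A_j)\geq 2c$ and $2\tau\|A_j\|\leq\kappa c^r$ for every $j\in J$;
\item $\tau\,\#J>\Lambda\big(m(A_a)^{r-1}+m(A_b)^{r-1}\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\tau_1=2^{-r-1}\kappa$ and choose $\theta\in(0,1)$ with $2\Lambda\theta^{r-1}<\tau_1$. Then put $\tau_2=\frac14\kappa(\theta/2)^r\theta^{d-1}$ and choose $n$ with $n\tau_2>2^r\Lambda$.

If there are $-n\leq a<0<b\leq n$ with $m(A_a)\leq\theta$ and $m(A_b)\leq\theta$, take $J=\{0\}$, $c=1/2$ and $\tau=\tau_1$.

Otherwise, for $(a,b)=(0,n)$ or for $(a,b)=(-n,0)$, we have $m(A_j)>\theta$ whenever $a\leq j\leq b$. From $m(A_j)^{d-1}\|A_j\|\leq|\det A_j|\leq 2$ we get $\|A_j\|\leq 2\theta^{1-d}$ and $m(A_j)\leq 2$ for these $j$. Take $J=\{a+1,\dots,b\}$, $c=\theta/2$ and $\tau=\tau_2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.orbit}]
Take $\kappa$ from Lemma~\ref{l.push}, and then $n$ from Lemma~\ref{l.linear} with $\Lambda=2^rL^4$. Given $f,x,K$, apply Lemma~\ref{l.linear} to $A_j=D_xf^j$ to obtain $a,b,J,c,\tau$. Choose unit vectors $u,u'\in T_xM$ with $|A_bu|=m(A_b)$ and $|A_au'|=m(A_a)$. They need not be independent. Changing the sign of $u'$ if necessary, we have $\langle u,u'\rangle\geq 0$, so that
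\begin{equation}\label{e.grid}
|pu+qu'|\geq 1\quad\text{for all integers } p,q\geq 0\text{ with }(p,q)\neq(0,0).
\end{equation}
All these data are now fixed, and $\rho>0$ will tend to $0$. We call {\em grid points} the points $\exp_x(\rho(pu+qu'))$, $0\leq p,q\leq r$.

\medskip
\noindent{\em The perturbation.}
For $a\leq j\leq b$ put
$$\xi_j=\exp_x\big(\#\{l\in J:l\leq j\}\;\tau\rho^ru\big).$$
Thus $\xi_a=x$, and $\xi_j=\xi_{j-1}$ if $j\notin J$. For $j\in J$ and $\rho$ small, the distance from $f^j(\xi_{j-1})$ to $f^j(\xi_j)$ is at most $2\tau\|A_j\|\rho^r\leq\kappa(c\rho)^r$. Lemma~\ref{l.push} gives a diffeomorphism that sends the first point to the second and is supported in the ball
$$Q_j=B\big(f^j(\xi_{j-1}),\,c\rho\big).$$
As $\rho\to0$, the balls $Q_j$ shrink to the distinct points $f^j(x)$, so they are disjoint. The product $h_\rho\in\cG$ of these diffeomorphisms thus satisfies $\|h_\rho-\Id\|_r\leq\eps$ and $\|h_\rho-\Id\|_0\leq 2c\rho$. Put $f_\rho=h_\rho f$. We will show that $f_\rho\in O(K)$ for all small $\rho$.

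\medskip
\noindent{\em Its effect on the grid.}
By construction $f_\rho$ sends $f^{j-1}(\xi_{j-1})$ to $f^j(\xi_j)$ for $a<j\leq b$. Now let $w\neq x$ be a grid point and let $j\in J$. By (\ref{e.grid}) and $m(A_j)\geq 2c$, the distance from $f^j(w)$ to $f^j(x)$ is at least $(2c-o(1))\rho$. The center of $Q_j$ is at distance $O(\rho^r)=o(\rho)$ from $f^j(x)$. Hence, for $\rho$ small, the points $f^j(w)$, $a<j\leq b$, avoid all the balls. We have obtained
\begin{equation}\label{e.orbits}
f_\rho^{b-a}(f^a(x))=f^b(\xi_b),\qquad f_\rho^{b-a}(f^a(w))=f^b(w)\ \text{ for every grid point }w\neq x.
\end{equation}

\medskip
\noindent{\em Its effect on a symmetry.}
Suppose that $f_{\rho_i}$ commutes with some $g_i\in K$ for a sequence $\rho_i\to0$. We may assume that $g_i$ converges to some $g\in K$, which then commutes with $f$. By hypothesis b, the two segments $\{f^j(g(x)):|j|\leq n\}$ and $\{f^j(x):|j|\leq n\}$ are disjoint. So for large $i$ we have $f_{\rho_i}^{b-a}=f^{b-a}$ on a fixed neighborhood of $f^a(g(x))=g(f^a(x))$. For large $i$ and every grid point $w$, it follows that
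$$g_i\circ f_{\rho_i}^{b-a}(f^a(w))=f_{\rho_i}^{b-a}\circ g_i(f^a(w))=f^{b-a}\circ g_i(f^a(w)).$$
Put $G_i^-=f^{-a}g_if^a$ and $G_i^+=f^{-b}g_if^b$. Applying $f^{-b}$ and using (\ref{e.orbits}), we find that $G_i^-(x)=G_i^+(\xi_b)$, and that $G_i^-$ and $G_i^+$ agree at all other grid points. By (\ref{e.grid}), only $(p,q)=(0,0)$ gives the grid point $x$. Therefore
$$\Delta_{\rho_i}G_i^--\Delta_{\rho_i}G_i^+=G_i^+(\xi_b)-G_i^+(x).$$

Divide this identity by $\rho_i^r$. Since $G_i^+\to g$ in the $C^1$ topology, the right-hand side tends to $\tau\,\#J\cdot D_xg(u)$, whose norm is at least $\tau\,\#J/L$. Bounding the left-hand side by Lemma~\ref{l.difference}, we get
$$\tau\,\#J\leq 2^rL^4\big(m(A_a)^{r-1}+m(A_b)^{r-1}\big).$$
This contradicts the second conclusion of Lemma~\ref{l.linear}.
\end{proof}

\section{Open sets of rigid diffeomorphisms}\label{s.rigid}

In this section we prove Theorem~\ref{t.rigid}. Let $\cU\subset\cG$ be a non-empty open set in which the rigid diffeomorphisms are dense. Since they form a $G_\delta$ set, they are residual in $\cU$. A periodic point $p$ of minimal period $\ell$ is {\em nondegenerate} if $1$ is not an eigenvalue of $D_pf^\ell$. Such a point persists under perturbation.

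\begin{lemma}\label{l.count}
Let $f\in\cU$. The eigenvalues of every nondegenerate periodic point of $f$ have modulus one, and there are at most $|\chi(M)|$ such points.
\end{lemma}

\begin{proof}
If $\tilde f^{n_i}\to\Id$, then $\tilde f^{\ell n_i}\to\Id$ for every $\ell$. So all eigenvalues of all periodic points of a rigid diffeomorphism $\tilde f$ have modulus one. The first assertion follows by approximation.

Suppose that $f$ has $s$ nondegenerate periodic points. They persist for a nearby rigid diffeomorphism $\tilde f\in\cS$. Choose a common multiple $n$ of their periods such that $\tilde f^n$ is homotopic to the identity. At a fixed point $p$ of $\tilde f^n$, the eigenvalues have modulus one, and they differ from $\pm1$ because $\tilde f\in\cS$. They come in conjugate pairs, so $\det(\Id-D_p\tilde f^n)>0$. The Lefschetz formula gives $s\leq\#\Fix(\tilde f^n)=\chi(M)$.
\end{proof}

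We will use the following standard perturbation. Let $p$ have minimal period $\ell$ for $f$. Cut off a small linear vector field in a chart centered at $p$, as in Lemma~\ref{l.push}, and compose $f$ with its time-one map. This keeps the orbit of $p$, and replaces $D_pf^\ell$ by any given nearby element of the linear, special linear or symplectic group, according to $\cG$. The perturbation is $C^r$ small and is supported in a prescribed neighborhood of $p$.

Once we know that no element of $\cU$ has a periodic point, the equality $\chi(M)=0$ follows from the Lefschetz theorem, since a rigid diffeomorphism has an iterate homotopic to the identity.

\subsection{The dissipative and volume-preserving cases}

Suppose that $\cG=\Diff^r(M)$, or that $\cG=\Diff^r_\mu(M)$ and $d\geq 3$. Hyperbolic matrices are dense in $GL(d,\RR)$, and in $SL(d,\RR)$ for $d\geq 3$. A periodic point of an element of $\cU$ could therefore be made hyperbolic without leaving $\cU$, which contradicts Lemma~\ref{l.count}. This proves Theorem~\ref{t.rigid} in these cases. The volume-preserving case with $d=2$ is a symplectic case.

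\subsection{The symplectic case}

Let $\cG=\Symp^r(M)$. By a theorem of E.~Zehnder \cite{Z}, the $C^\infty$ symplectomorphisms are dense in $\cG$. We prove two lemmas with opposite conclusions, which shows that $\cU$ cannot exist. The first uses the Birkhoff--Lewis theorem in the form proved by J.~Moser; it plays a similar role in \cite{GG}.

\begin{thmempty}[\cite{M}]
Let $p$ be a fixed point of a smooth symplectic map, with eigenvalues $\lambda_1^{\pm1},\dots,\lambda_{d/2}^{\pm1}$ of modulus one. Suppose that $\prod_k\lambda_k^{j_k}\neq1$ for all integers $j_k$ with $1\leq\sum_k|j_k|\leq4$, and that the twist matrix of the Birkhoff normal form at $p$ is invertible. Then every neighborhood of $p$ contains infinitely many periodic orbits.
\end{thmempty}

\begin{lemma}\label{l.none}
No element of $\cU$ has a periodic point.
\end{lemma}

\begin{proof}
Suppose that $f\in\cU$ has a periodic point $p$ of minimal period $\ell$. After perturbation, we may assume first that $p$ is nondegenerate, and then that $f$ is smooth. By Lemma~\ref{l.count}, the eigenvalues at $p$ have modulus one for $f$ and for all nearby maps. A perturbation of $D_pf^\ell$ removes the resonances of order at most $4$. Let $I_k$ be the actions in Birkhoff coordinates for $f^\ell$ at $p$. Composing $f$ with the time-$t$ map of a Hamiltonian supported near $p$, and equal to $\sum_kI_k^2$ on a smaller neighborhood, adds a nonzero constant times $t\Id$ to the twist matrix. That matrix is then invertible for small $t\neq0$.

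By the theorem above, some element of $\cU$ has infinitely many periodic orbits. Local perturbations make more than $|\chi(M)|$ of them nondegenerate, which contradicts Lemma~\ref{l.count}.
\end{proof}

For the second lemma we recall some facts about smooth symplectic isotopies $(\psi^t)_{t\in[0,1]}$ with $\psi^0=\Id$; see \cite[Chapter 10]{MS}. The {\em flux} of $(\psi^t)$ is the class in $H^1(M,\RR)$ whose value on a loop is the $\omega$-area of the cylinder swept out by that loop.
\begin{itemize}
\item The flux is additive under composition of isotopies. Conjugating an isotopy by a symplectomorphism $f$ transforms its flux by $(f^{-1})^*$.
\item A smooth symplectomorphism that is $C^1$ close to $\Id$ is the endpoint of a symplectic isotopy that stays $C^1$ close to $\Id$ (A.~Weinstein).
\item The endpoint of an isotopy with zero flux is a Hamiltonian diffeomorphism (A.~Banyaga \cite{Ba}).
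\end{itemize}
We also need the following consequence of the homological Arnold conjecture.

\begin{thmempty}[\cite{FO,LT}]
Every smooth Hamiltonian diffeomorphism of a closed symplectic manifold has a fixed point.
\end{thmempty}

\begin{lemma}\label{l.some}
Every rigid $f\in\Symp^r(M)$ is a $C^r$ limit of symplectomorphisms that have a periodic point.
\end{lemma}

\begin{proof}
By rigidity and Zehnder's theorem, there are smooth symplectomorphisms $f_i\to f$ and integers $n_i\geq1$ such that $f_i^{n_i}\to\Id$, both in the $C^r$ topology. For large $i$, join $\Id$ to $f_i^{n_i}$ by a symplectic isotopy $(\psi_i^t)$, in such a way that $\psi_i^t\to\Id$ uniformly in $t$. Let $\alpha_i$ be its flux.

For large $i$, the cylinder swept out by a smooth loop $\gamma$ is homotopic, relative to its boundary, to the cylinder made of the short geodesics from $\gamma$ to $f_i^{n_i}(\gamma)$. In particular $\alpha_i\to0$. The same description holds for the isotopy $(f_i\psi_i^tf_i^{-1})$, which has the same endpoint and also stays uniformly close to $\Id$. The two isotopies thus have the same flux, that is, $f_i^*\alpha_i=\alpha_i$.

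Let $(\varphi_i^t)$ be the flow of the vector field that is $\omega$-dual to the harmonic form in the class $-\alpha_i/n_i$. Its flux over $[0,1]$ is $-\alpha_i/n_i$, and $\varphi_i^1\to\Id$ in the $C^\infty$ topology. The isotopy
$$t\mapsto\varphi_i^t\circ(f_i\varphi_i^tf_i^{-1})\circ\dots\circ(f_i^{n_i-1}\varphi_i^tf_i^{1-n_i})\circ\psi_i^t$$
joins $\Id$ to $(\varphi_i^1f_i)^{n_i}$, and its flux is $n_i(-\alpha_i/n_i)+\alpha_i=0$. So $(\varphi_i^1f_i)^{n_i}$ is Hamiltonian and has a fixed point. Since $\varphi_i^1f_i\to f$ in the $C^r$ topology, the lemma follows.
\end{proof}

As $\cU$ is open and contains a rigid diffeomorphism, Lemmas~\ref{l.none} and~\ref{l.some} contradict each other. This ends the proof of Theorem~\ref{t.rigid}, and with it the proof of Theorem~\ref{t.main}.

\begin{thebibliography}{DWWX}

\bibitem[Ba]{Ba} A. Banyaga, Sur la structure du groupe des diff\'eomorphismes qui pr\'eservent une forme symplectique. {\em Comment. Math. Helv.} {\bf 53} (1978), 174--227.

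\bibitem[BCVW]{BCVW} C. Bonatti, S. Crovisier, G. Vago and A. Wilkinson, Local density of diffeomorphisms with large centralizers. {\em Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 41} (2008), 925--954.

\bibitem[BCW1]{BCW1} C. Bonatti, S. Crovisier and A. Wilkinson, $C^1$-generic conservative diffeomorphisms have trivial centralizer. {\em J. Mod. Dyn.} {\bf 2} (2008), 359--373; arXiv:0710.3989.

\bibitem[BCW2]{BCW2} C. Bonatti, S. Crovisier and A. Wilkinson, The $C^1$ generic diffeomorphism has trivial centralizer. {\em Publ. Math. Inst. Hautes \'Etudes Sci.} {\bf 109} (2009), 185--244.

\bibitem[Bu1]{Bu1} L. Burslem, Centralizers of partially hyperbolic diffeomorphisms. {\em Ergodic Theory Dynam. Systems} {\bf 24} (2004), 55--87.

\bibitem[Bu2]{Bu2} L. Burslem, Centralizers of area preserving diffeomorphisms on $S^2$. {\em Proc. Amer. Math. Soc.} {\bf 133} (2005), 1101--1108.

\bibitem[DWWX]{DWWX} D. Damjanovi\'c, A. Wilkinson, C. Wu and D. Xu, On ergodicity and symmetry for affine systems. arXiv:2611.14187.

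\bibitem[F]{F} T. Fisher, Trivial centralizers for Axiom A diffeomorphisms. {\em Nonlinearity} {\bf 21} (2008), 2505--2517.

\bibitem[FO]{FO} K. Fukaya and K. Ono, Arnold conjecture and Gromov--Witten invariant. {\em Topology} {\bf 38} (1999), 933--1048.

\bibitem[GG]{GG} V. Ginzburg and B. G\"urel, On the generic existence of periodic orbits in Hamiltonian dynamics. {\em J. Mod. Dyn.} {\bf 3} (2009), 595--610.

\bibitem[Ki]{Ki} J. King, The commutant is the weak closure of the powers, for rank-1 transformations. {\em Ergodic Theory Dynam. Systems} {\bf 6} (1986), 363--384.

\bibitem[Ko]{Ko} N. Kopell, Commuting diffeomorphisms. In {\em Global Analysis}, Proc. Sympos. Pure Math. XIV (1970), 165--184.

\bibitem[LT]{LT} G. Liu and G. Tian, Floer homology and Arnold conjecture. {\em J. Differential Geom.} {\bf 49} (1998), 1--74.

\bibitem[MS]{MS} D. McDuff and D. Salamon, {\em Introduction to Symplectic Topology}. Third edition, Oxford University Press, 2017.

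\bibitem[M]{M} J. Moser, Proof of a generalized form of a fixed point theorem due to G.~D. Birkhoff. In {\em Geometry and Topology}, Lecture Notes in Math. {\bf 597} (1977), 464--494.

\bibitem[PY]{PY} J. Palis and J.-C. Yoccoz, Rigidity of centralizers of diffeomorphisms. {\em Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 22} (1989), 81--98.

\bibitem[R]{R} R. C. Robinson, Generic properties of conservative systems. {\em Amer. J. Math.} {\bf 92} (1970), 562--603.

\bibitem[RV]{RV} J. Rocha and P. Varandas, The centralizer of $C^r$-generic diffeomorphisms at hyperbolic basic sets is trivial. {\em Proc. Amer. Math. Soc.} {\bf 146} (2018), 247--260.

\bibitem[Sm1]{Sm1} S. Smale, Stable manifolds for differential equations and diffeomorphisms. {\em Ann. Scuola Norm. Sup. Pisa} {\bf 17} (1963), 97--116.

\bibitem[Sm2]{Sm2} S. Smale, Dynamics retrospective: great problems, attempts that failed. {\em Phys. D} {\bf 51} (1991), 267--273.

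\bibitem[Sm3]{Sm3} S. Smale, Mathematical problems for the next century. {\em Math. Intelligencer} {\bf 20} (1998), no.~2, 7--15.

\bibitem[To]{To} Y. Togawa, Centralizers of $C^1$-diffeomorphisms. {\em Proc. Amer. Math. Soc.} {\bf 71} (1978), 289--293.

\bibitem[Y]{Y} J.-C. Yoccoz, Centralisateurs et conjugaison diff\'erentiable des diff\'eomorphismes du cercle. {\em Ast\'erisque} {\bf 231} (1995), 89--242.

\bibitem[Z]{Z} E. Zehnder, Note on smoothing symplectic and volume preserving diffeomorphisms. In {\em Geometry and Topology}, Lecture Notes in Math. {\bf 597} (1977), 828--854.

\end{thebibliography}

\end{document}
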